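\documentclass[reqno,12pt]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\M{{\mathcal M}}
\def\K{{\mathcal K}}
\def\OO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cF{{\mathcal F}}
\def\fsl{{\mathfrak{sl}}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Log Calabi--Yau integrable systems and $P=W$]
{Log Calabi--Yau integrable systems, fibrewise translations and $P=W$}
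\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $P=W$ theorem for Lagrangian fibrations of log Calabi--Yau varieties with a logarithmic symplectic form. The Lie algebra $\fsl_3$ acts on the cohomology of such a variety, and an automorphism of the cohomology ring exchanges the Hodge grading with a splitting of the perverse filtration. For trigonometric symplectic forms, it carries the weight filtration to the perverse filtration. The theorem applies to the generalized discrete Toda lattices, to all dimer integrable systems, and to moduli of stable one-dimensional sheaves on the complement of a nodal anticanonical curve in a rational surface.
\end{abstract}

\maketitle

\section{Introduction}

We study the cohomology of algebraic integrable systems whose symplectic form has logarithmic poles at infinity. Our model is the generalized discrete Toda lattice, which Inoue, Lam and Pylyavskyy \cite{ILP} constructed from a network on a torus. Its reduced phase space has two descriptions. The network weights make it an algebraic torus. The spectral data make it birational to a family of Jacobians, on which the $R$-matrix dynamics acts by translations. The dimer systems of Goncharov and Kenyon \cite{GK} have the same two descriptions.

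Allowing sheaves on singular spectral curves, one obtains a smooth symplectic variety $\M$ and a projective map $\pi:\M\to\C^g$, given by the integrals of motion. The ring $H^*(\M)$ then has two filtrations: the weight filtration $W$, which detects the torus, and the perverse filtration $P$, which is defined by $\pi$. They do not agree. The symplectic class has weight $4$ and perversity $1$, while the theta class has weight $2$ and perversity $2$. We prove that there is a ring automorphism $\Phi$ with
$$
\Phi\big(W_{2p}H^*(\M,\C)\big)=P_pH^*(\M,\C)\qquad\text{for all } p.
$$
We also find a transcendental time evolution $\tau$ of the system such that $P_p$ is the limit of $(\tau^*)^nW_{2p}$ as $n\to\infty$.

Neither networks nor spectral curves are needed for this. Our main result, Theorem \ref{thm:main}, holds for every Lagrangian fibration, over any smooth base, of a smooth log Calabi--Yau variety with a logarithmic symplectic form. In this generality the Hodge filtration takes the place of $W$. No assumption is made on the singular fibres.

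\medskip

The $P=W$ conjecture of de Cataldo, Hausel and Migliorini \cite{CHM} concerns Hitchin systems. It was proved by Maulik and Shen \cite{MS} and by Hausel, Mellit, Minets and Schiffmann \cite{HMMS}, using tautological generators of the cohomology. Hitchin systems have exact symplectic forms and are not covered by our theorem. For compact hyperk\"ahler manifolds, Shen and Yin \cite{SY} proved that perverse numbers equal Hodge numbers, by means of the Lie algebra of \cite{LL,Ve}; see also \cite{HLSY}. For a smooth base, their identity is the case of empty boundary in our theorem. Zhang \cite{Z1,Z2} proved $P=W$ identities for cluster surfaces and for isolated cluster varieties.

The closest earlier works are those of Schnell and Harder. Schnell \cite{Sch} constructed an $\fsl_3$ action on the perverse--Hodge complexes of any Lagrangian fibration. These are coherent complexes on the base, and they compute the singular cohomology when the base is compact. We adopt his $\fsl_3$ picture, but our proof is independent of his. Harder \cite{Ha} proved a hard Lefschetz theorem for the symplectic class, assuming a smooth compactification on which the form is logarithmic and nondegenerate. This is a version of the curious hard Lefschetz property of \cite{LS,Me}. Multiplicative splittings of perverse filtrations are also constructed in \cite{MD}; our concern is the symmetry between such a splitting and the Hodge grading.

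\medskip

The proof uses two derivations of the cohomology ring. One is the commutator of a relatively ample class with contraction by the Poisson bivector. To define it we construct an orbifold compactification of $\M$. The other comes from fibrewise translations, which need not be algebraic. The main step is to show that contraction lowers the perverse filtration. This follows from an inequality of the type found in Kempf's theory of instability \cite{Ke}. The two derivations then lead to an $\fsl_2$, whose Weyl element is $\Phi$.

\medskip
\noindent{\bf Outline.}
In \S\ref{sec:setup} we fix notation, state the main results, and give examples. In \S\ref{sec:operators} we introduce the compactification and the operators on cohomology; the longer proofs are in \S\ref{sec:proofs}. In \S\ref{sec:sl3} we construct the $\fsl_3$ action and prove $P=W$. In \S\ref{sec:sheaves} we verify the hypotheses for sheaves on surfaces, and in particular for toric networks.

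\medskip
\noindent{\bf Future directions.}
Our automorphism $\Phi$ is defined with complex coefficients. We do not know whether a diffeomorphism of $\M$ induces such an automorphism. It would also be interesting to treat the intersection cohomology of singular phase spaces, and to read off the $\fsl_3$ character from the network.

\section{Log Calabi--Yau integrable systems}\label{sec:setup}

\subsection{Filtrations}
All varieties are over $\C$. Let $\M$ be a smooth connected quasi-projective variety of dimension $2g>0$, with a closed nondegenerate algebraic $2$-form $\sigma$. Let $\pi:\M\to B$ be a \emph{Lagrangian fibration}: a projective surjection with connected fibres onto a smooth quasi-projective variety, whose general fibre is Lagrangian. By Matsushita \cite[Theorem 1]{Mat}, every fibre has dimension $g$, and $\sigma$ pulls back to zero on a resolution of every fibre. We fix the Chern class $\eta$ of a $\pi$-ample line bundle. We write $H=H^*(\M,\C)$, and $L_\gamma$ for multiplication by $\gamma\in H$.

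Let $I^{p,q}$ be Deligne's splitting of the mixed Hodge structure $(F,W)$ on $H$. It is functorial and compatible with products. Thus $H_p:=\bigoplus_q I^{p,q}$ is a grading of the algebra $H$ that splits $F$. An operator has \emph{Hodge degree} $d$ if it maps each $H_p$ to $H_{p+d}$. Let $h$ act on $H_p$ by $p-g$. We have $\eta\in H_1$.

The decomposition theorem \cite{BBD} gives $R\pi_*\Q\simeq\bigoplus_l\cP_l[-g-l]$ with $\cP_l$ semisimple perverse sheaves. The \emph{perverse filtration} is
$$
P_lH^i=\bigoplus_{l'\le l}H^{i-g-l'}(B,\cP_{l'}\otimes\C).
$$
Each $P_l$ is a mixed Hodge substructure \cite{CM}, so it is graded by Hodge degree. An operator has \emph{perversity} $\le d$ if it maps each $P_l$ to $P_{l+d}$. For $\gamma\in H^2$, the operator $L_\gamma$ has perversity $\le 2$. By relative hard Lefschetz, $\eta^j$ induces isomorphisms
\begin{equation}\label{eq:RHL}
\cP_{g-j}\simeq\cP_{g+j},\qquad \Gr^P_{g-j}H\simeq\Gr^P_{g+j}H\qquad (j\ge0).
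\end{equation}

\begin{lem}\label{lem:low}
We have $P_{-1}=0$, $\eta\in P_2$, and $P_0H^2=\pi^*H^2(B)$. A local section of $R^1\pi_*\C$ that vanishes at all regular values of $\pi$ is zero.
\end{lem}
\begin{proof}
A simple summand of $\cP_l$ with support of codimension $c$ also occurs in $\cP_{2g-l}$, so it contributes to $R^{2g-l+c}\pi_*\Q$. The fibres have dimension $g$, so $c\le l$. Hence $\cP_l=0$ for $l<0$, and $\cP_0=\Q_B[g]$. In particular $1\in P_0$ and $\eta\in P_2$. Finally, $R^1\pi_*\Q=\mathcal H^{-g}(\cP_1)$ is the direct image of a local system on a dense open subset.
\end{proof}

\subsection{The log Calabi--Yau condition}\label{sec:logCY}
A regular form on a smooth variety is \emph{logarithmic} if it has logarithmic poles on one, equivalently every, simple normal crossing (snc) compactification. Logarithmic $j$-forms are closed, and are identified with $F^jH^j$ \cite{De}. The condition can be tested at each divisorial valuation, where logarithmic $1$-forms have a basis $\dlog t,dx_2,\ldots,dx_n$. Under a finite extension of function fields such a basis pulls back to a basis. So if $f$ is generically finite and dominant, a form is logarithmic if and only if its pullback by $f$ is. Moreover, a logarithmic top form has a pole along a divisorial valuation if and only if its pullback has a pole along any one extension of that valuation.

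\begin{definition}\label{def:logCY}
The pair $(\M,\sigma)$ is \emph{log Calabi--Yau} if
\begin{enumerate}
\item $\sigma$ is logarithmic, and
\item $\M$ has a normal projective compactification $Z_0$ whose boundary is the support of an effective Cartier divisor, such that $\sigma^g$ has a pole along every boundary component.
\end{enumerate}
The form $\sigma$ is \emph{trigonometric} if there is a generically finite dominant morphism $\M'\to\M$, with $\M'$ smooth, such that a nonzero constant multiple of $\sigma$ pulls back to $\sum_j\dlog u_j\wedge\dlog v_j$ for some units $u_j,v_j$.
\end{definition}

The boundary may be empty, and $Z_0$ may be singular. For example, a form with constant rational coefficients in logarithmic cluster coordinates is trigonometric.

\subsection{Main results}

\begin{thm}\label{thm:main}
Suppose that $(\M,\sigma)$ is log Calabi--Yau. There is a bigrading $H=\bigoplus_{p,l}H_{p,l}$ of the algebra $H$, compatible with cohomological degree, with the following properties.
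\begin{enumerate}
\item[(i)] $H_p=\bigoplus_l H_{p,l}$ and $P_l=\bigoplus_p\bigoplus_{l'\le l}H_{p,l'}$.
\item[(ii)] The Lie algebra $\fsl_3$ acts on $H$, and its simple coroots act on $H_{p,l}$ by $l-g$ and $p-l$. The $\fsl_2$ of the second simple root acts by derivations.
\item[(iii)] There is a degree-preserving algebra automorphism $\Phi$ of $H$ with $\Phi(H_{p,l})=H_{l,p}$.
\end{enumerate}
In particular, for all $i,p,l$,
$$
\dim\Gr_F^p\Gr^P_lH^i=\dim\Gr_F^l\Gr^P_pH^i,\qquad \dim\Gr^P_pH^i=\dim\Gr_F^pH^i .
$$
\end{thm}

\begin{thm}\label{thm:PW}
Suppose in addition that $\sigma$ is trigonometric. Then $H$ is of Hodge--Tate type, and $\Phi(W_{2p})=\Phi(W_{2p+1})=P_p$ for all $p$. If moreover $B=\C^g$, then there is a biholomorphism $\tau$ of $\M$ over $B$, acting by translations on the smooth fibres, such that
$$
P_p=\lim_{n\to\infty}(\tau^*)^nW_{2p}
$$
in the Grassmannian of $H$, for all $p$.
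\end{thm}

The proofs are in \S\ref{sec:sl3}. Our examples come from surfaces. Let $Y$ be a smooth projective rational surface, let $D_Y\in|-K_Y|$ be a reduced curve with at most nodes, and set $U=Y\setminus D_Y$. Let $C_0\subset U$ be a smooth connected projective curve of genus $g\ge1$, and let $B$ be the set of members of $|C_0|$ contained in $U$. These may be reducible or nonreduced. Fix a polarization and an integer $\chi$ such that every semistable one-dimensional sheaf with Euler characteristic $\chi$ and Fitting support in $B$ is stable. This always holds for $\chi=1$. Let $\M$ be the connected component of the moduli space of these sheaves that contains the line bundles on smooth curves.

\begin{thm}\label{thm:surfaces}
The variety $\M$ is smooth, $B\simeq\C^g$, and the support map $\pi:\M\to B$ is a Lagrangian fibration for the Mukai form $\sigma$. The pair $(\M,\sigma)$ is log Calabi--Yau. If $D_Y$ is singular, then $\sigma$ is trigonometric.
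\end{thm}

See \S\ref{sec:pfsurfaces} for the proof.

\subsection{Examples}

\subsubsection{Toric networks and dimers}
Let $\Delta$ be a convex lattice polygon with $g\ge1$ interior lattice points. Consider the Laurent polynomials with Newton polygon $\Delta$ and with prescribed coefficients along the boundary of $\Delta$. They form a space $B$ as in Theorem \ref{thm:surfaces}, with $D_Y$ singular; see \S\ref{sec:polygons}. Take $\chi=1$, so that the general fibre of $\pi$ is the Picard variety of degree $g$. For general boundary coefficients, the spectral transform identifies $\M$ birationally with a symplectic leaf of the dimer system of $\Delta$ \cite{GK,Fo}.

The $(n,m,k)$ network of \cite{ILP} gives the triangle with vertices $(0,n)$, $(k,0)$ and $(k+m,0)$. Fix general values for the products of the weights along the wires, and divide by the snake path torus. The quotient has dimension
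$$
mn-m-\gcd(n,k)-\gcd(n,m+k)+2=2g,
$$
and it is birational to $\M$ by \cite[Theorem 5.4 and Proposition 7.15]{ILP}. When $\gcd(n,m+k)>1$, all spectral curves are tangent to the toric boundary, and reducible curves occur in $B$. Theorems \ref{thm:main} and \ref{thm:PW} hold in all these cases. The $R$-matrix evolutions act on the smooth fibres by translations \cite[Theorem 7.3]{ILP}, so $\tau$ commutes with them.

\subsubsection{Elliptic surfaces}
Let $\M$ be the complement of a fibre of type $I_r$, $0\le r\le9$, in a rational elliptic surface. Then $b_0=1$, $b_2=11-r$, and the other Betti numbers vanish. The $\fsl_3$-module $H$ is the sum of $9-r$ trivial modules and a three-dimensional module with basis $1,\sigma,\eta$.

Condition (2) of Definition \ref{def:logCY} cannot be dropped. On the complement of a smooth fibre in an elliptic K3 surface, $\sigma$ is logarithmic, but $\Gr_F^0H^2\neq0$ and $P_0H^2=0$.

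\subsubsection{Curve counting}
For $\M$ as in Theorem \ref{thm:surfaces}, we obtain
$$
\sum_{i,l}(-1)^i\dim\Gr^P_lH^i\,y^l=\sum_{i,p}(-1)^i\dim\Gr_F^pH^i\,y^p .
$$
The left side encodes Gopakumar--Vafa invariants in the sense of \cite{MT}. Thus the $\chi_y$-genus of $\M$ determines these invariants in every genus.

\section{Operators on cohomology}\label{sec:operators}

\subsection{Compactification}
We say that $(Z,D)$ is an \emph{orbifold snc pair} if, locally analytically, it is the quotient of a smooth snc pair by a finite group acting freely in codimension one. Forms on $Z$ are understood in the orbifold sense.

\begin{thm}\label{thm:orbifold}
If $(\M,\sigma)$ is log Calabi--Yau, then $\M=Z\setminus D$ for a projective orbifold snc pair $(Z,D)$ such that $\sigma$ is an everywhere nondegenerate section of $\Omega^2_Z(\log D)$.
\end{thm}

For $B=\C^g$, condition (2) of Definition \ref{def:logCY} can be checked at a single divisor.

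\begin{prop}\label{prop:criterion}
Suppose that $B=\C^g$, that $\sigma$ is logarithmic, and that $\sigma^g$ has a pole along a divisorial valuation whose centre on $\PP^g$ is the hyperplane at infinity. Then $(\M,\sigma)$ is log Calabi--Yau.
\end{prop}

See \S\ref{sec:mmp} and \S\ref{sec:local} for the proofs.

\subsection{Contraction}
From now until \S\ref{sec:sheaves}, except in the proof of Proposition \ref{prop:criterion}, the pair $(\M,\sigma)$ is log Calabi--Yau. We also write $\sigma$ for its class in $H^2\cap H_2$. The first assertion below is the argument of \cite{Ha}, applied to $Z$.

\begin{prop}\label{prop:Lambda}
There is an operator $\Lambda$ on $H$, of degree $-2$ and Hodge degree $-2$, with $[L_\sigma,\Lambda]=h$. In particular,
\begin{equation}\label{eq:SHL}
L_\sigma^j:H_{g-j}\xrightarrow{\ \sim\ }H_{g+j}\qquad(j\ge0).
\end{equation}
The operator $N:=[L_\eta,\Lambda]$ is a derivation of Hodge degree $-1$, and $N\sigma=\eta$.
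\end{prop}
\begin{proof}
By \cite[\S1]{St}, the logarithmic de Rham complex of an orbifold snc pair computes $H$ with its Hodge filtration, and its spectral sequence degenerates at $E_1$. Deligne's splitting therefore gives $H^{p+q}\cap H_p=H^q(Z,\Omega^p_Z(\log D))$, compatibly with products. We compute these groups with the Dolbeault algebra of the orbifold.

Let $\Lambda$ be contraction with the bivector inverse to $\sigma$, normalized so that $[L_\sigma,\Lambda]=h$ on the exterior algebra at each point. It is holomorphic, so it acts on cohomology. Locally $\Lambda$ is a sum of products $\iota_a\iota_b$, where $a,b$ are logarithmic vector fields. Represent $\eta$ by a $(1,1)$-form. Then $\iota_a\iota_b\eta=0$, so $[\iota_a\iota_b,L_\eta]$ is a combination of the derivations $(\iota_a\eta)\iota_b$ and $(\iota_b\eta)\iota_a$. Hence $N$ is a derivation. Finally $[N,L_\sigma]=[L_\eta,[\Lambda,L_\sigma]]=[h,L_\eta]=L_\eta$.
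\end{proof}

\subsection{Translations}
Let $\K\subset H^2$ be the space of classes that vanish on every fibre of $\pi$. It is a mixed Hodge substructure, and the Leray spectral sequence gives an exact sequence
\begin{equation}\label{eq:leray}
H^2(B,\C)\longrightarrow\K\longrightarrow H^1(B,R^1\pi_*\C).
\end{equation}
We have $\sigma\in\K$. Indeed, the restriction of $\sigma$ to a fibre lies in $F^2$ and vanishes on a resolution. It therefore lies in $F^2\cap W_1=0$ \cite{De}.

\begin{prop}\label{prop:tau}
There are a rational number $\kappa\ne0$ and commuting diffeomorphisms $\tau_c$ of $\M$ over $B$, for $c\in H^1(B,R^1\pi_*\Z)$, which act by translations on the smooth fibres and satisfy:
\begin{enumerate}
\item[(i)] $\tau_c^*-1$ has perversity $\le-1$;
\item[(ii)] $\tau_c^*\eta-\eta$ lies in $\K$, and its image in $H^1(B,R^1\pi_*\C)$ is $\kappa c$.
\end{enumerate}
If $B=\C^g$, the $\tau_c$ can be chosen biholomorphic.
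\end{prop}

See \S\ref{sec:pftau} for the proof. The relation between periods of Hamiltonian flows and $R^1\pi_*\Z$ is familiar from the theory of Tate--Shafarevich twists \cite{Mar,AR}. Part (i) is a form of the homotopy lemma of \cite{LN}.

\begin{cor}\label{cor:X}
There is a logarithmic $2$-form $\beta$ on $B$ and a degree-preserving derivation $X$ of $H$, of Hodge degree $1$ and perversity $\le-1$, with $X\eta=\sigma+\pi^*\beta$. The pair $(\M,\sigma+\pi^*\beta)$ is again log Calabi--Yau.
\end{cor}
\begin{proof}
By (i), $\tau_c^*$ is a unipotent algebra automorphism, so $\log\tau_c^*$ is a derivation of perversity $\le-1$. By Lemma \ref{lem:low}, $(\log\tau_c^*)\eta\equiv\tau_c^*\eta-\eta$ modulo $\pi^*H^2(B)$. The integral classes $c$ span $H^1(B,R^1\pi_*\C)$, since the sheaf is constructible. So by (ii) and \eqref{eq:leray}, some linear combination of the $\log\tau_c^*$ sends $\eta$ into $\sigma+\pi^*H^2(B)$. Let $X$ be its component of Hodge degree $1$. This is a derivation of perversity $\le-1$, and $X\eta=\sigma+\pi^*\beta$ with $\beta\in F^2H^2(B)$.

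Where $\pi$ is smooth, $\sigma$ lies in the ideal generated by $\pi^*\Omega^1_B$, and $\pi^*\beta$ lies in its square. The $(g+1)$-st power of this ideal is zero. Hence $(\sigma+\pi^*\beta)^g=\sigma^g$, which gives the last assertion.
\end{proof}

\section{Proofs from Section \ref{sec:operators}}\label{sec:proofs}

\subsection{Minimal models and proof of Proposition \ref{prop:criterion}}\label{sec:mmp}
We use the following theorem of Birkar \cite[Theorem 1.8]{Bi}. Let $(\tilde Z,\tilde D)$ be a $\Q$-factorial dlt pair, projective with connected fibres over a normal variety $Z_0$. Suppose that $K_{\tilde Z}+\tilde D\sim E\ge0$, where $E$ is \emph{very exceptional}: no component of $E$ dominates $Z_0$, and every prime divisor of $Z_0$ is the image of a prime divisor not contained in $E$. Then a minimal model program over $Z_0$ terminates with a $\Q$-factorial dlt pair on which the transform of $E$ is zero.

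We apply this to an snc compactification $(\tilde Z,\tilde D)$ of $\M$, with $E=\dv(\sigma^g)+\tilde D$. This divisor is effective because $\sigma$ is logarithmic, and it is supported in $\tilde D$.

For Proposition \ref{prop:criterion}, choose $\tilde Z$ mapping to $\PP^g$ and containing the given valuation as a divisor. This divisor is not in $E$, so $E$ is very exceptional over $\PP^g$. The program changes nothing over $\C^g$. On the resulting model, the boundary is the support of the pullback of the hyperplane at infinity, and $\sigma^g$ has a pole along each component. This proves the proposition.

For Theorem \ref{thm:orbifold}, choose $\tilde Z$ mapping to the variety $Z_0$ of Definition \ref{def:logCY}. Then $E$ is exceptional over $Z_0$, and the program changes nothing over $\M$. We obtain a projective $\Q$-factorial dlt pair $(Z,D)$ with $\dv(\sigma^g)=-D$. The set $Z\setminus\M$ is the support of a Cartier divisor pulled back from $Z_0$, so it equals $D$.

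\subsection{Proof of Theorem \ref{thm:orbifold}}\label{sec:local}
It remains to find the local structure of $(Z,D)$. The argument is in the spirit of Kaledin's product decomposition of symplectic singularities \cite{Kal}. Let $D_1,\ldots,D_r$ be the components of $D$ through a point $x\in D$.

\smallskip
\emph{Step 1: a cover.}
On an affine neighbourhood of $x$ that meets no other component of $D$, write $aD_i=\dv(\varphi_i)$ with $a>0$. Let $Z'$ be the normalization of this neighbourhood in the Galois extension generated by the $t_i=\varphi_i^{1/a}$. The cover is \'etale in codimension one, hence \'etale over the smooth locus. The divisor $D'=\dv(t_1\cdots t_r)$ is reduced, and $Z'\setminus D'$ is smooth. The pair $(Z',D')$ is log canonical, and its lc centres map onto those of $(Z,D)$ \cite[\S2.3]{Ko}. So $(Z',D')$ is dlt, with no lc centre of codimension greater than $r$.

Fix $x'$ over $x$. Near $x'$, let $S$ be the subscheme with ideal $I=(t_1,\ldots,t_r)$. By \cite[Theorems 4.16 and 4.19]{Ko}, its support near $x'$ is a minimal lc centre of codimension $r$. It is normal and carries a boundary making it klt. In particular it has rational singularities, and $Z'$ is Cohen--Macaulay \cite[Theorem 5.22]{KM}. Thus $t_1,\ldots,t_r$ is a regular sequence. Since $S$ is generically reduced, it is reduced. It follows that at a smooth point of $S$, the variety $Z'$ is smooth and the $t_i$ are part of a coordinate system.

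On the snc locus of $(Z',D')$, whose complement has codimension at least two, $\sigma$ is a nondegenerate logarithmic form. It therefore suffices to prove that $S$ is smooth at $x'$.

\smallskip
\emph{Step 2: an Euler vector field.}
Along $S_{\rm reg}$, the restriction of $\sigma$ as a section of $\Omega^2(\log D')$ has the form
$$
\sum_{i<j}a_{ij}\dlog t_i\wedge\dlog t_j+\sum_i\dlog t_i\wedge\rho_i+\sigma_S ,
$$
where $a_{ij},\rho_i,\sigma_S$ are regular forms on $S_{\rm reg}$ of degrees $0,1,2$. Since $d\sigma=0$, the $a_{ij}$ are constant and the $\rho_i$ are closed. Let $e=\sum_it_i\partial/\partial t_i$, a well-defined section of the logarithmic tangent bundle restricted to $S_{\rm reg}$. Then $\iota_e\sigma=\sum_ib_i\dlog t_i+\rho$, with $b_i$ constant and $\rho$ closed.

Because $S$ is klt, $\rho$ extends to a resolution $f:\tilde S\to S$ \cite[Theorem 1.4]{GKKP}. We have $R^1f_*\OO=0$, so $R^1f_*\Z=0$ by the exponential sequence. Thus $\rho$ has a holomorphic primitive near $f^{-1}(x')$. By normality the primitive descends to $S$, and we extend it to a holomorphic function $\psi$ on $Z'$ near $x'$. Define a logarithmic vector field $w$ on the snc locus by
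$$
\iota_w\sigma=\sum_ib_i\dlog t_i+d\psi .
$$
By normality, $w$ extends to a derivation of the analytic local ring at $x'$, and each $w(t_i)/t_i$ is holomorphic. Along $S_{\rm reg}$ we have $w=e$. Since $S$ is reduced, this gives
\begin{equation}\label{eq:euler}
w(\OO_{Z',x'})\subset I,\qquad w(t_i)\equiv t_i \pmod{I^2}.
\end{equation}

\smallskip
\emph{Step 3: a product decomposition.}
Let $R$ be the completed local ring at $x'$. By \eqref{eq:euler}, $w$ acts on $I^nR/I^{n+1}R$ as the scalar $n$. So $w$ is diagonalizable on each $R/I^nR$, and the subring $R_0=\ker w$ maps isomorphically onto $R/IR=\widehat\OO_{S,x'}$. As the $t_i$ form a regular sequence, $R=R_0[[t_1,\ldots,t_r]]$.

Let $\mathfrak m$ be the maximal ideal of $R_0$. The prime ideal $\mathfrak mR$ does not contain $t_1\cdots t_r$. Since $Z'\setminus D'$ is smooth and the algebraic local ring at $x'$ is excellent, $R_{\mathfrak mR}$ is regular. It is faithfully flat over $R_0$, so $R_0$ is regular. Hence $S$ is smooth at $x'$. \qed

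\subsection{Proof of Proposition \ref{prop:tau}}\label{sec:pftau}
We work in the analytic topology. Let $s$ be a smooth $(1,0)$-form on an open set $V\subset B$. The equation $\iota_{v_s}\sigma=\pi^*s$ defines a vector field $v_s$ on $\pi^{-1}V$. The Hamiltonian vector fields of local coordinates on $B$ commute and are tangent to the compact fibres. So the time-one flow $e^s$ of $v_s$ exists, and $e^{s+s'}=e^se^{s'}$. It is holomorphic when $s$ is. A smooth fibre $A=\pi^{-1}(b)$ becomes a torsor under $T_b^*B/\Gamma_b$, for a lattice $\Gamma_b\simeq H_1(A,\Z)$.

Represent $\eta$ by a closed real $(1,1)$-form. For $\xi\in H^1(\pi^{-1}V,\Z)$, represented by a closed $1$-form, consider the current
$$
s_\xi=\pi_*(\sigma\wedge\eta^{g-1}\wedge\xi).
$$
It is closed. The integrand has components of types $(g+1,g)$ and $(g+2,g-1)$, and $\pi_*$ lowers the type by $(g,g)$. So $s_\xi$ has type $(1,0)$, and is therefore a holomorphic $1$-form on all of $V$.

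Let $b$ be a regular value, and let $\gamma_\xi\in\Gamma_b$ be Poincar\'e dual to $(\eta^{g-1}\xi)|_A$. Let $\tilde u$ be a lift along $A$ of a vector $u\in T_bB$. Since $\sigma|_A=0$,
$$
s_\xi(u)=\pm\int_A\iota_{\tilde u}\sigma\wedge\eta^{g-1}\wedge\xi=\pm\int_{\gamma_\xi}\iota_{\tilde u}\sigma=\pm\gamma_\xi(u).
$$
Here and below the signs depend only on conventions. Thus $s_\xi(b)=\pm\gamma_\xi$. By continuity, $s_\xi$ depends only on the class of $\xi$, and $e^{s_\xi}$ is the identity on $\pi^{-1}V$.

Represent $c$ by a \v Cech cocycle $(\xi_{ij})$ on a cover $(V_i)$. A partition of unity gives smooth $(1,0)$-forms $s_i$ with $s_i-s_j=s_{\xi_{ij}}$. If $B=\C^g$, we may take the $s_i$ holomorphic, since $H^1(B,\Omega^1)=0$. The maps $e^{s_i}$ glue to a diffeomorphism $\tau_c$, and these diffeomorphisms commute.

Over $V_i$, the maps $e^{ts_i}$ give an isotopy over $V_i$ from the identity to $\tau_c$. So $\tau_c^*$ is the identity on $R\pi_*\Q|_{V_i}$. Morphisms of perverse sheaves are determined locally, so $\tau_c^*$ is the identity on each $\cP_l$, and hence on $\Gr^PH$. This proves (i).

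The isotopy also gives $\tau_c^*\eta-\eta=d\theta_i$ over $V_i$, where
$$
\theta_i=\int_0^1(e^{ts_i})^*\iota_{u_i}\eta\,dt
$$
and $u_i$ is the real vector field generating $e^{ts_i}$. So $\tau_c^*\eta-\eta\in\K$, and its image under \eqref{eq:leray} is, up to sign, the cocycle $[\theta_i-\theta_j]$. On a smooth fibre $A$, write $\eta|_A=\eta_A+d\phi$ with $\eta_A$ translation invariant. Up to an exact form, $\theta_i|_A=\iota_{u_i}\eta_A+\tau_c^*\phi-\phi$. Therefore $[\theta_i-\theta_j]|_A=\pm[\iota_{\gamma_\xi}\eta_A]$, where $\xi=\xi_{ij}$.

Put $d=\int_A\eta^g>0$. For an invariant $1$-form $\xi'$ on $A$, contracting the identity $\eta_A^g\wedge\xi'=0$ gives
$$
g\int_A\iota_{\gamma_\xi}\eta_A\wedge\eta_A^{g-1}\wedge\xi'=\pm d\,\xi'(\gamma_\xi)=\pm d\int_A\xi\wedge\eta_A^{g-1}\wedge\xi' .
$$
By hard Lefschetz on $A$, we get $[\iota_{\gamma_\xi}\eta_A]=\pm(d/g)\,\xi|_A$. By Lemma \ref{lem:low}, $[\theta_i-\theta_j]=\pm(d/g)\,\xi_{ij}$ as sections of $R^1\pi_*\C$. This proves (ii), with $\kappa=\pm d/g$. \qed

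\section{The $\fsl_3$ action}\label{sec:sl3}

The statement of Theorem \ref{thm:main} does not involve $\sigma$, so we may replace $\sigma$ by the form $\sigma+\pi^*\beta$ of Corollary \ref{cor:X}. We apply Proposition \ref{prop:Lambda} to this form. We have $X\eta=\sigma$ and $X\sigma\in H^2\cap H_3=0$, so
\begin{equation}\label{eq:heis}
[X,L_\eta]=L_\sigma,\qquad [X,L_\sigma]=[L_\eta,L_\sigma]=0 .
\end{equation}
In particular, $L_\sigma$ has perversity $\le1$.

\subsection{The perversity of $\Lambda$}
Let $d_{p,l}=\dim\Gr^P_lH_p$, and define
$$
m_F=\sum(p-g)^2d_{p,l},\qquad m_P=\sum(l-g)^2d_{p,l},\qquad m_{FP}=\sum(p-g)(l-g)\,d_{p,l}.
$$
Since $\eta\in H_1$, \eqref{eq:RHL} gives $d_{p,g-j}=d_{p+j,g+j}$. Pairing these terms, we find
\begin{equation}\label{eq:mFP}
m_{FP}=\sum_{j>0}j^2\dim\Gr^P_{g+j}H=\tfrac12m_P .
\end{equation}
For a decreasing filtration $G$ of $H$ indexed by real numbers, set $\|G\|^2=\sum_aa^2\dim\Gr_G^aH$.

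\begin{lem}\label{lem:norm}
If $XG^a\subset G^{a+2}$ for all $a$, then $\|G\|^2\ge m_F$.
\end{lem}
\begin{proof}
By \eqref{eq:heis}, conjugation by $\exp(tL_\eta)$ sends $X$ to $X-tL_\sigma$. So $L_\sigma-X/t$ raises the filtration $\exp(tL_\eta)G$ by $2$. Let $t\to\infty$ along a subsequence. By compactness of the flag variety, we obtain a filtration $G'$ with the same graded dimensions as $G$ and with $L_\sigma G'^a\subset G'^{a+2}$. The filtrations $s^hG'$, for $s>0$, have the same properties. Their limit as $s\to0$ is graded by Hodge degree, so we may assume that $G'$ is.

Set $\mu_j=\sum_aa\dim\Gr^a_{G'}H_{g+j}$. The isomorphism \eqref{eq:SHL} raises $G'$ by $2j$, so $\mu_j-\mu_{-j}\ge2j\dim H_{g+j}$ for $j>0$. Hence
$$
m_F=\sum_{j>0}2j^2\dim H_{g+j}\le\sum_{j\in\Z}j\mu_j\le m_F^{1/2}\,\|G\| ,
$$
by the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{prop:lower}
The operator $\Lambda$ has perversity $\le-1$.
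\end{prop}
\begin{proof}
For real $t$ with $|t|<1$, let $G^a$ be the sum of the spaces $H_p\cap P_l$ with
$$
(1-t)(p-g)-(1+t)(l-g)\ge a .
$$
Since $X$ maps $H_p\cap P_l$ to $H_{p+1}\cap P_{l-1}$, it raises $G$ by $2$. By Lemma \ref{lem:norm} and \eqref{eq:mFP},
\begin{align*}
m_F\le\|G\|^2&=(1-t)^2m_F-2(1-t^2)m_{FP}+(1+t)^2m_P\\
&=m_F+2t(m_P-m_F)+t^2(m_F+2m_P).
\end{align*}
This holds for small $t$ of both signs, so $m_P=m_F$.

Now set $\nu_j=\sum_l(l-g)\,d_{g+j,l}$. The isomorphism \eqref{eq:SHL} has perversity $\le j$, so $\nu_j-\nu_{-j}\le j\dim H_{g+j}$ for $j>0$. Equality holds exactly when
\begin{equation}\label{eq:strict}
L_\sigma^j(H_{g-j}\cap P_l)=H_{g+j}\cap P_{l+j}\qquad\text{for all } l.
\end{equation}
But
$$
m_{FP}=\sum_{j>0}j(\nu_j-\nu_{-j})\le\sum_{j>0}j^2\dim H_{g+j}=\tfrac12m_F=\tfrac12m_P=m_{FP}.
$$
So \eqref{eq:strict} holds for all $j$.

For $a\in\frac12\Z$, let $Q_a=\bigoplus_pH_p\cap P_{\lfloor a+p/2\rfloor}$. This subspace is stable under $h$ and $L_\sigma$, and it satisfies hard Lefschetz by \eqref{eq:strict}. Its Lefschetz decomposition shows that it is stable under $\Lambda$. Taking $a=l-p/2$, we get $\Lambda(H_p\cap P_l)\subset P_{l-1}$.
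\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:lower}, the derivation $N=[L_\eta,\Lambda]$ has perversity $\le1$. So $\delta=[X,N]$ is a derivation that preserves the degree, the Hodge grading and $P$. From \eqref{eq:heis} and $N\sigma=\eta$ we obtain
\begin{equation}\label{eq:two}
[L_\eta,[\Lambda,X]]=h-\delta,\qquad [\delta,L_\eta]=[X,L_{N\eta}]-L_\eta .
\end{equation}

Let $V=\Gr^PH$, bigraded by $(p,l)$. The operators in the first row below induce operators on $V$, whose names and bidegrees are in the second and third rows.
$$
\begin{array}{ccccc}
L_\eta & X & [\Lambda,X] & N & \delta\\ \hline
e_1 & e_2 & f_1 & f_2 & h_2\\
(1,2) & (1,-1) & (-1,-2) & (-1,1) & (0,0)
\end{array}
$$
Set $h_1=h-h_2$. Then $[e_1,f_1]=h_1$ and $[e_2,f_2]=h_2$. The operator $[X,L_{N\eta}]$ has perversity $\le1$, so \eqref{eq:two} gives $[h_2,e_1]=-e_1$. Hence $[h_1,e_1]=2e_1$.

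By \eqref{eq:RHL}, there is an $\fsl_2$-triple $(e_1,h_P,f_P)$ on $V$, where $h_P$ acts by $l-g$. The induced action on $\mathrm{End}(V)$ shows:
\begin{equation}\label{eq:inj}
(\ad e_1)^j\text{ is injective on operators of $l$-degree $-d$, for $0\le j\le d$.}
\end{equation}
Now $f_1-f_P$ has $l$-degree $-2$, and $(\ad e_1)^2(f_1-f_P)=[e_1,h_1-h_P]=0$. So $f_1=f_P$. Therefore
$$
h_1=l-g,\qquad h_2=p-l\qquad\text{on } V.
$$

Next, $[L_\eta,N]=-L_{N\eta}$ has perversity $\le2$, so $[e_1,f_2]=0$. Also $[L_\sigma,[\Lambda,X]]=[h,X]=X$, so $[[e_2,e_1],f_1]=e_2$. Hence
$$
[e_1,[e_2,f_1]]=[[e_1,e_2],f_1]+[e_2,h_1]=-e_2+e_2=0,
$$
and $[e_2,f_1]=0$ by \eqref{eq:inj}. The brackets of $h_1,h_2$ with the $e_i,f_i$ are read off from the bidegrees, and give the Cartan matrix of type $A_2$. The Serre relations then hold because $V$ is finite-dimensional. Thus $\fsl_3$ acts on $V$.

We return to $H$. On $H_p$, the derivation $\delta$ preserves $P$ and acts on $\Gr^P_l$ by $p-l$. These scalars are distinct, so the eigenspaces
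$$
H_{p,l}=\{v\in H_p\mid\delta v=(p-l)v\}
$$
split $P$. They form a bigrading of the algebra, because $\delta$ is a derivation. This proves (i), and identifies $H$ with $V$. Under this identification, $e_2$ and $f_2$ are homogeneous components of the derivations $X$ and $N$, so they are derivations. This proves (ii).

Finally, $\Phi=\exp(e_2)\exp(-f_2)\exp(e_2)$ is a degree-preserving algebra automorphism. It commutes with the grading by $p+l$ and changes the sign of $h_2=p-l$. This proves (iii). \qed

\subsection{Proof of Theorem \ref{thm:PW}}
Here $\sigma$ is the original form. On $\M'$, a nonzero multiple of $\sigma$ has a rational class of type $(2,2)$. Pullback to $\M'$ respects Deligne's splitting and is injective on $F^2H^2$. Hence $\sigma\in I^{2,2}$, and the image of $\sigma$ in $\Gr^W_4H^2$ is proportional to a rational class.

That $H$ is of Hodge--Tate type now follows as in \cite{Ha}. The operator $L_\sigma$ preserves $\bigoplus_{p-q=d}I^{p,q}$ for each $d$. By \eqref{eq:SHL}, the mean of $p$ on this space, if it is nonzero, equals $g$. By Hodge symmetry, the mean of $q$ is also $g$. So $d=0$. It follows that $W_{2p}=W_{2p+1}=\bigoplus_{p'\le p}H_{p'}$, and $\Phi$ maps this space onto $P_p$.

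Suppose now that $B=\C^g$. Then $\beta=0$, $P_0H^2=0$, and $\K=H^1(B,R^1\pi_*\C)$. By \eqref{eq:inj}, an operator of perversity $\le-1$ is determined by its commutator with $L_\eta$. So for each $\gamma\in\K$ there is a unique operator $X_\gamma$ of perversity $\le-1$ with $[X_\gamma,L_\eta]=L_\gamma$. It is a linear combination of the commuting operators $\log\tau_c^*=\kappa X_c$, and $X_\sigma=X$. By uniqueness, if $\gamma\in H_p$ then $X_\gamma$ has Hodge degree $p-1$.

The weights of $H^2$ are at least $2$, so $H^2=I^{1,1}\oplus I^{2,2}$ and $N\eta=0$. Thus $\delta\eta=-\eta$ and $\delta\sigma=\sigma$; that is, $\eta\in H_{1,2}$ and $\sigma\in H_{2,1}$. By uniqueness again, $X$ is bihomogeneous, so $X=e_2$.

Since $\K$ is a rational mixed Hodge substructure containing $\sigma$, there is an integral class $c=\lambda\sigma+\gamma$ in $\K$ with $\lambda\ne0$ and $\gamma\in\K\cap H_1$. Put $\tau=\tau_c$. The operator $X_\gamma$ preserves $W$ and commutes with $X$, so
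$$
(\tau^*)^nW_{2p}=\exp(n\kappa\lambda e_2)W_{2p}.
$$
The subspace $W_{2p}$ is stable under $h_2$ and $f_2$. So its orbit under the group $SL_2$ of the triple $(e_2,h_2,f_2)$ is an image of the flag variety $\PP^1$. On $\PP^1$, the translates of the base point by $\exp(te_2)$ converge, as $|t|\to\infty$, to its translate by the Weyl element. Hence the limit is $\Phi(W_{2p})=P_p$. \qed

\section{Sheaves on log Calabi--Yau surfaces}\label{sec:sheaves}

We use the notation of Theorem \ref{thm:surfaces}. Let $\omega$ be a $2$-form on $Y$ with divisor $-D_Y$. It is a logarithmic form on $U$.

\subsection{The moduli space and its symplectic form}
We have $H^1(Y,\OO)=0$ and $\OO(C_0)|_{C_0}\simeq K_{C_0}$, so $|C_0|\simeq\PP^g$. The bundle $\OO(C_0)$ is trivial on $D_Y$, and $H^0(D_Y,\OO)=\C$ because $H^1(Y,K_Y)=0$. So a member of $|C_0|$ either misses $D_Y$ or contains it. The latter members form a hyperplane $B_\infty$, and $B\simeq\C^g$. The moduli space of semistable sheaves on $Y$ is projective \cite{Si}, so $\pi$ is projective.

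Let $F\in\M$. Since $K_Y$ is trivial near the support of $F$, Serre duality and Riemann--Roch show that $\Ext^i(F,F)$ has dimension $1,2g,1$ for $i=0,1,2$. Let $F_A$ be a deformation of $F$ over $A=\C[t]/t^n$. Then $\Hom(F_A,F_A)=A$, and by duality $\Ext^2(F_A,F_A)\simeq A$. So the differentials vanish in the minimal complex $A\to A^{2g}\to A$ that represents $R\Hom(F_A,F_A)$. Thus $\Ext^1$ commutes with base change, and $\M$ is smooth of dimension $2g$ by the $T^1$-lifting criterion \cite{Ka}. It is therefore irreducible. The fibre of $\pi$ over a smooth curve is a Picard variety, so $\pi$ is surjective with connected fibres.

Let $\cF$ be a flat family of sheaves with compact support in $U$, over a smooth variety $T$. Following Mukai \cite{Mu}, we define a $2$-form $\sigma_\cF$ on $T$ by composing the Kodaira--Spencer map with the pairing
$$
\Ext^1(F,F)^{\otimes2}\longrightarrow\Ext^2(F,F)\overset{\omega}{\simeq}\Ext^2(F,F\otimes K_Y)\xrightarrow{\ \rm tr\ }H^2(Y,K_Y)=\C ;
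$$
see \cite[Chapter 10]{HL}. The form $\sigma_\cF$ commutes with base change, and is unchanged by tensoring with a line bundle on $T$. It therefore defines a $2$-form $\sigma$ on $\M$, which is nondegenerate by Serre duality. It is additive in short exact sequences of flat families, since the Kodaira--Spencer classes respect the subsheaf and the trace is additive.

We normalize the trace so that the family of points $\OO_x$, $x\in U$, gives $\omega$. The family $\OO_C$, $C\in B$, gives zero. Indeed, each of its Kodaira--Spencer classes factors as $\OO_C\to\OO(-C)[1]\to\OO_C[1]$, so the product of two of them factors through an element of $\Ext^1(\OO(-C),\OO(-C))=0$.

\subsection{Proof of Theorem \ref{thm:surfaces}}\label{sec:pfsurfaces}
Fix a general very ample curve $\Gamma\subset Y$. Consider tuples $(C,x_0,x_1,\ldots,x_g)$, where $C\in B$ is smooth and transverse to $\Gamma$, the point $x_0$ lies in $C\cap\Gamma$, and $x_1,\ldots,x_g\in C$. Let $T$ be a connected component of the smooth variety of such tuples. We have maps
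$$
\M\longleftarrow T\longrightarrow U^g,
$$
given by $\OO_C(x_1+\cdots+x_g+(\chi-1)x_0)$ and by $(x_1,\ldots,x_g)$. Both are generically finite and dominant. For the first this is Jacobi inversion. For the second, $g$ general points of $C$ impose independent conditions on $H^0(C,K_C)$, so they determine $C$ within $|C_0|$.

The point $x_0$ moves in a curve, so $x_0^*\omega=0$. By additivity, the pullback of $\sigma$ to $T$ is
\begin{equation}\label{eq:sep}
x_1^*\omega+\cdots+x_g^*\omega .
\end{equation}
Hence $\sigma$ is closed and vanishes on the general fibre of $\pi$. By \S\ref{sec:logCY}, it is logarithmic. If $D_Y$ is singular, then $(Y,D_Y)$ has a toric model after blowing up nodes \cite[Proposition 1.3]{GHK}. So $\omega$ is a constant multiple of $\dlog u\wedge\dlog v$ on a dense torus, and $\sigma$ is trigonometric.

It remains to check the hypothesis of Proposition \ref{prop:criterion}. Let $D_1$ be a component of $D_Y$. The $g$-th power of \eqref{eq:sep} has a pole along the divisor $D_1\times Y^{g-1}$ of $Y^g$. Consider the rational map $Y^g\dashrightarrow|C_0|$ that sends $g$ points to the curve through them. A general point of $D_1$ imposes the condition $C\in B_\infty$, and $g-1$ further general points determine a unique member of $B_\infty$. So the map is defined at the generic point of $D_1\times Y^{g-1}$, and sends this divisor into $B_\infty$.

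The image is dense in $B_\infty$. This is clear for $g=1$. For $g\ge2$, the linear system $B_\infty$ maps $Y$ to an irreducible nondegenerate subvariety of $\PP^{g-1}$. A general hyperplane is spanned by $g-1$ general points of its intersection with this subvariety, which proves the claim.

Extend the valuation of $D_1\times Y^{g-1}$ to $\C(T)$, and restrict it to $\C(\M)$. We obtain a divisorial valuation with centre $B_\infty$ on $|C_0|$. By \S\ref{sec:logCY}, $\sigma^g$ has a pole along it. So $(\M,\sigma)$ is log Calabi--Yau. \qed

\subsection{Newton polygons}\label{sec:polygons}
Let $\Delta$ have $g\ge1$ interior lattice points, and consider the Laurent polynomials $f$ with Newton polygon $\Delta$ and prescribed boundary coefficients. Let $Y_0$ be the minimal resolution of the toric surface of $\Delta$. The closures $C_f\subset Y_0$ of the curves $f=0$ avoid the torus fixed points. They all meet the toric boundary in the same divisor $\sum_xm_x\,x$.

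The general $C_f$ is connected, and it is smooth on the torus by Bertini's theorem. It is smooth at $x$ if $m_x=1$. If $m_x\ge2$, the corresponding edge has lattice length at least $2$. In that case $\Delta$ has an interior lattice point at distance one from the edge. To see this, take an interior lattice point at distance at least two, if there is one, and join it to the edge. The resulting triangle meets the line at distance one in a closed segment of length at least $1$, contained in the interior of $\Delta$. A general coefficient at such a lattice point makes $C_f$ smooth at $x$. By adjunction, the general $C_f$ has genus $g$.

Blow up $m_x$ times over each $x$, always at the point of the strict transform of the toric boundary. Call the result $Y$, and let $D_Y$ be the strict transform of the boundary. It is an anticanonical cycle of rational curves, and the strict transform $C_0$ of a general $C_f$ is disjoint from it. The polynomials $f$ form an affine space of dimension $g$, so they give exactly the members of $|C_0|$ disjoint from $D_Y$. Thus Theorems \ref{thm:main}, \ref{thm:PW} and \ref{thm:surfaces} apply to every polygon $\Delta$ with an interior lattice point, and to every choice of boundary coefficients.

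\end{document}
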